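\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bI}{\mathbf I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\sR}{\mathsf R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Isoperimetric inequalities on metric manifolds]{Isoperimetric inequalities and de Rham theory on metric manifolds}
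\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Metric currents, metric manifolds, isoperimetric inequality, Poincar\'e inequality for forms, Hodge Laplacian}
\subjclass[2020]{49Q15, 53C23, 30L99, 58J50}

\begin{document}

\begin{abstract}
We prove that an Ahlfors $n$-regular, linearly locally contractible metric $n$-manifold satisfies Euclidean isoperimetric inequalities in every dimension and Poincar\'e inequalities for forms of every degree. This extends a theorem of Semmes to all degrees, and shows that metric currents compute the singular homology of such manifolds. As an application we prove the uniform spectral gap for the Hodge Laplacian, conjectured by Lott, on noncollapsed manifolds with sectional curvature bounded below.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{sem96}, Semmes discovered that a metric $n$-manifold supports a Poincar\'e inequality as soon as its balls of radius $r$ have measure comparable to $r^n$ and contract inside balls of comparable radius. These manifolds have become a standard setting for geometric mapping theory \cite{hr02,hs02}. Semmes's theorem concerns functions and, dually, curves and hypersurfaces. Objects of the other degrees are also available: the currents of Ambrosio and Kirchheim \cite{ak00}, and the polylipschitz forms which Pankka and Soultanis \cite{ps1} constructed as their pre-dual. These constructions do not tell us, however, whether a small cycle is a boundary, or whether currents detect the homology of the space.

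In this article we extend Semmes's theorem to all degrees. Under his two hypotheses we prove the isoperimetric inequalities of Federer and Fleming \cite{ff60}, a de Rham homotopy formula with the Euclidean kernel estimate, and the de Rham theorem for currents.

Basso, Marti and Wenger \cite{bmw25} have constructed the fundamental class of a metric manifold as an integral current and used it to prove an isoperimetric inequality in codimension one. Marti \cite{mar26} compares the homology of integral currents with singular homology in dimension one and in codimension one. The general results in other dimensions start from Lipschitz contractions or from cone inequalities; see Gromov \cite{gro83} and Wenger \cite{wen05} for fillings, and Riedweg--Sch\"appi \cite{rs09} and Mitsuishi \cite{mit19} for homology. Local Lipschitz contractibility is also assumed in the application of polylipschitz forms to BLD-mappings in \cite{ps2}. It does not follow from Semmes's hypotheses; see Section \ref{sec:final}.

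\subsection*{Isoperimetric inequalities}
Let $n\ge2$. A \emph{metric $n$-manifold} is a complete separable metric space $X$ which is a topological $n$-manifold without boundary. Let $\mu$ be its Hausdorff $n$-measure. We call $X$ \emph{controlled} if there are $A,\kappa\ge1$ and $0<R_0\le\infty$ such that, for all $x\in X$ and $0<r<R_0$,
\begin{itemize}
\item[(AR)] $A^{-1}r^n\le\mu(B(x,r))\le Ar^n$, and
\item[(LA)] the inclusion $B(x,r)\hookrightarrow B(x,\kappa r)$ induces the zero map in reduced singular homology with integer coefficients.
\end{itemize}
Condition (LA) holds, in particular, if $B(x,r)$ is contractible in $B(x,\kappa r)$. The numbers $n,A,\kappa$ are the \emph{data} of $X$. We do not assume that $X$ is compact, orientable or smoothable.

We denote by $\bN_k(X)$ and $\bI_k(X)$ the compactly supported normal and integral $k$-currents. A \emph{cycle} is a current $T$ with $\partial T=0$; for $k=0$ this means $T(1)=0$.

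\begin{theorem}\label{thm:iso}
Let $X$ be a controlled metric $n$-manifold and $k\ge1$. Every cycle $T\in\bI_k(X)$ with $\bM(T)<cR_0^k$ is the boundary of a current $S\in\bI_{k+1}(X)$ satisfying
\[
\bM(S)\le C\,\bM(T)^{(k+1)/k}.
\]
The support of $S$ lies within distance $C\,\bM(T)^{1/k}$ of $\spt T$. The constants $c,C>0$ depend only on the data.
\end{theorem}

Theorem \ref{thm:iso} is deduced from a cone inequality, which turns out to be equivalent to the topological hypothesis.

\begin{theorem}\label{thm:cone}
Let $X$ be a metric $n$-manifold satisfying {\rm(AR)}. The following conditions are equivalent.
\begin{enumerate}
\item Condition {\rm(LA)} holds for some $\kappa$, possibly with a smaller $R_0$.
\item There are $C\ge1$ and $R_1>0$ such that, for all $k\ge0$ and $R<R_1$, every cycle $T\in\bI_k(X)$ supported in a ball $B(x,R)$ bounds a current $S\in\bI_{k+1}(X)$ supported in $B(x,CR)$ with $\bM(S)\le CR\,\bM(T)$.
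\end{enumerate}
\end{theorem}

\subsection*{Poincar\'e inequalities and the de Rham theorem}
For a measure $\nu$ on $X$ and $t>0$, let
\[
\cI_t\nu(x)=\int_{B(x,t)}d(x,y)^{1-n}\ud\nu(y).
\]
Our second main result is a metric counterpart of the regularization of de Rham and of the homotopy operator of Iwaniec and Lutoborski \cite{il93}.

\begin{theorem}\label{thm:hom}
Let $X$ be a controlled metric $n$-manifold and $0<r<cR_0$. There are linear maps $\sR\colon\bN_k(X)\to\bN_k(X)$ and $\sH\colon\bN_k(X)\to\bN_{k+1}(X)$, $k\ge 0$, for which $\partial\sR=\sR\partial$ and
\begin{equation}\label{eq:hom}
T=\sR T+\partial\sH T+\sH\partial T,
\end{equation}
the last term being omitted for $k=0$. The mass measures of $\sR T$ and $\sH T$ are absolutely continuous, and
\begin{equation}\label{eq:kernel}
\frac{\mathrm d\|\sR T\|}{\mathrm d\mu}(x)\le C\,\frac{\|T\|(B(x,Cr))}{r^n},\qquad
\frac{\mathrm d\|\sH T\|}{\mathrm d\mu}(x)\le C\,\cI_{Cr}\|T\|(x)
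\end{equation}
almost everywhere. Given a ball $B$ of radius $r$, one may also arrange that, for $T$ supported in $B$, we have $\sR T=0$ if $k\ge1$ and $\sR T=T(1)\mu(B)^{-1}\mu\lfloor B$ if $k=0$. The constants $c,C>0$ depend only on the data.
\end{theorem}

By duality we obtain a pointwise Poincar\'e inequality for forms.

\begin{corollary}\label{cor:poincare}
Let $X$, $r$ and $B$ be as above and $k\ge1$. Let $\omega$ be a linear functional on $\bN_k(X)$, and let $g\ge0$ be a Borel function with $|\omega(\partial S)|\le\int g\ud\|S\|$ for all $S\in\bN_{k+1}(X)$. Then $\eta=\omega\circ\sH$ satisfies
\[
|\omega(T)-\eta(\partial T)|\le C\int\cI_{Cr}(g\mu)\ud\|T\|
\]
for all $T\in\bN_k(X)$ supported in $B$.
\end{corollary}

By \cite[Theorems 1.1 and 1.3]{ps1}, this applies to a compactly supported polylipschitz form $\omega$, with $g=\|\bar d\omega\|$. For $k=0$ and a point mass $T$, the same argument gives Semmes's estimate $|u(x)-u_B|\le C\,\cI_{Cr}(g\mu)(x)$. The usual bounds for Riesz potentials \cite[Chapter 3]{hei01} turn these estimates into Sobolev--Poincar\'e inequalities.

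For $1\le p\le\infty$, let $\bN^p_k(X)$ consist of those $T\in\bN_k(X)$ for which $\|T\|$ and, if $k\ge1$, $\|\partial T\|$ have densities in $L^p(\mu)$.

\begin{theorem}\label{thm:derham}
Let $X$ be a controlled metric $n$-manifold. Then, for all $k\ge0$ and $1\le p\le\infty$,
\[
H_k(\bI_*(X))\cong H_k(X;\Z),\qquad H_k(\bN_*(X))\cong H_k(\bN^p_*(X))\cong H_k(X;\R).
\]
If $X$ is compact and $k\ge1$, every class in $H_k(\bI_*(X))$ contains a cycle of least mass.
\end{theorem}

\subsection*{Application: The spectrum of the Hodge Laplacian}
Since the constants depend only on the data, these results also have consequences for smooth manifolds. Let $\lambda_{p,j}(M)$ be the $j$th positive eigenvalue, counted with multiplicity, of the Hodge Laplacian on the $p$-forms of a closed Riemannian manifold $M$.

\begin{theorem}\label{thm:spec}
Let $M$ be a closed connected Riemannian $n$-manifold which is controlled and satisfies $\vol M\le\Theta R_0^n$. Then
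\[
\lambda_{p,j}(M)\ge c\,(j/\vol M)^{2/n}
\]
for all $0\le p\le n$ and $j\ge1$, where $c>0$ depends only on the data and on $\Theta$.
\end{theorem}

\begin{corollary}\label{cor:lott}
For $n\ge2$ and $D,v>0$ there is $c=c(n,D,v)>0$ such that every closed Riemannian $n$-manifold $M$ with $\sec\ge-1$, $\diam M\le D$ and $\vol M\ge v$ satisfies $\lambda_{p,j}(M)\ge c\,j^{2/n}$ for all $0\le p\le n$ and $j\ge1$.
\end{corollary}

The case $j=1$ was conjectured by Lott \cite{lot04}. Colbois and Courtois \cite{cc90} had proved it under a two-sided bound on the sectional curvature. Honda and Mondino \cite{hm25} treat $1$-forms on $4$-manifolds with bounded Ricci curvature.

\subsection*{Method}
We use Poincar\'e duality in place of cones. A simplicial chain at scale $r$ has no evident refinement of controlled mass, but a cochain at scale $r$ can be pulled back to every finer scale. We therefore convert a $k$-simplex into an $(n-k)$-cochain, pull it back, and cap it with a fundamental chain at a scale $\delta\ll r$. Since the exponent in (AR) is the dimension of the manifold, the result has mass at most $Cr^k$ for all $\delta$. Letting $\delta\to0$, we realize simplicial chains as currents in $X$ (Section \ref{sec:duality}). An iteration then gives Theorems \ref{thm:iso} and \ref{thm:cone} (Section \ref{sec:filling}). The other results are proved in Sections \ref{sec:homotopy} and \ref{sec:appl}.

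Several ingredients are adapted from earlier work. Duality with bounded displacement appears in Kapovich--Kleiner \cite{kk05}, and fundamental currents are obtained by simplicial approximation in \cite{bmw25}. The double complex in Section \ref{sec:filling} is that of Weil \cite{wei52}. Fillings are built from approximations at successive scales by Young \cite{you13} and by Basso--Wenger--Young \cite{bwy23}.

\section{Chains on nets}\label{sec:nets}

From now on $X$ is a metric $n$-manifold satisfying (AR). The letters $c$ and $C$ and the symbol $\lesssim$ refer to constants depending only on the data and on the parameters $K,K'$ of the statement at hand. A length is \emph{small} if it is less than $cR_0$ for a suitable such $c$. Closed balls of radius less than $R_0/2$ are totally bounded by (AR), and hence compact.

An \emph{$r$-net} is a maximal set $N\subset X$ whose points have mutual distances at least $r$. If $R\ge r$ is small, a ball of radius $R$ contains $\lesssim(R/r)^n$ points of $N$. We order each net by enumerating it.

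\subsection{Simplicial chains and cochains}
Let $G$ be $\Z$ or $\R$; we omit $G$ from the notation when $G=\Z$. For $E\subset X$ and $p\ge-1$, let $C_p(E;G)$ be the $(p+1)$st exterior power of the free $G$-module on $E$. It is spanned by the \emph{simplices} $[v_0,\dots,v_p]=v_0\wedge\dots\wedge v_p$, and $C_{-1}(E;G)=G$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ refer to the basis of simplices. The simplicial boundary, including the augmentation, is denoted by $b$. It satisfies
\begin{equation}\label{eq:cone}
b(v\wedge\sigma)=\sigma-v\wedge b\sigma.
\end{equation}
All chain maps below preserve augmentations. The simplices of diameter at most $s$ span a subcomplex $C_*(E,s;G)$.

For $j\ge0$, let $C^j(E,s)=\operatorname{Hom}(C_j(E,s),\Z)$, with coboundary $b^*u=u\circ b$, and let $C^{-1}(E,s)=0$. A cochain is \emph{supported in} a set if it vanishes on every simplex having a vertex outside that set.

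\begin{lemma}\label{lem:carrier}
Let $F,F'\colon C_*(E,s)\to C_*(E';G)$ be chain maps such that the vertices of $F\sigma$ and $F'\sigma$ lie within distance $t$ of $\sigma$, for every simplex $\sigma$. Then $F-F'=bh+hb$, where $h$ has the same property and vanishes in degree $-1$. In particular, $h$ takes values in $C_*(E',s+2t;G)$.
\end{lemma}
\begin{proof}
Define $h$ by induction on the degree. The chain $F\sigma-F'\sigma-hb\sigma$ is a cycle with vertices within distance $t$ of $\sigma$. By \eqref{eq:cone} it bounds the cone from one of these vertices.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $M$ be a matrix with entries in $\{0,\pm1\}$ and at most $m$ rows and columns. If $Mw=u$ has a solution $w$ over $G$, it has one with $\|w\|_1\le C(m)\|u\|_1$.
\end{lemma}
\begin{proof}
The image of $M$ is a free $G$-module, so $M$ has a linear right inverse on it. This extends linearly to the real span of the image, and is therefore bounded. There are only finitely many matrices $M$.
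\end{proof}

\subsection{Partitions}
An \emph{$r$-partition with values in $E$} assigns to each $x\in X$ a finite convex combination $\varphi(x)=\sum_v\varphi_v(x)[v]$ of points of $E\cap\bar B(x,3r)$. It induces a chain map
\[
\varphi\colon C_*(X,r)\to C_*(E,7r;\R),\qquad[x_0,\dots,x_p]\mapsto\varphi(x_0)\wedge\dots\wedge\varphi(x_p).
\]
For an $r$-net $N$, with $r$ small, we use three kinds of partitions.
\begin{itemize}
\item A nearest point map $\pi\colon X\to N$.
\item A \emph{Lipschitz partition}, for which $\spt\varphi_v\subset\bar B(v,2r)$ and $\Lip(\varphi_v)\lesssim1/r$.
\item A \emph{ball partition} $q\colon X\to N$. Here radii $t_v\in(r,2r)$ are given, and $q(x)$ is the first $v\in N$ with $d(x,v)\le t_v$.
\end{itemize}
The maps $\pi$ and $q$ preserve integer coefficients. The pull-back of a finitely supported cochain by a Lipschitz partition is, near the diagonal, a polylipschitz function in the sense of \cite{ps1}.

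The last claim of the next lemma is a case of the inequality between the Nagata and Assouad dimensions \cite{lr15}.

\begin{lemma}\label{lem:shell}
Let $0<\eta\le1$. The radii $t_v$ can be chosen so that the shells $\Sigma_v=\{x:|d(x,v)-t_v|\le\eta r\}$ satisfy
\begin{equation}\label{eq:shell}
\mu(\Sigma_{v_1}\cap\dots\cap\Sigma_{v_j})\lesssim\eta^jr^n
\end{equation}
for distinct $v_1,\dots,v_j\in N$ and $1\le j\le n+1$. A set of diameter at most $\eta r$ on which $q$ takes $j+1$ values is contained in $j$ of the shells. In particular, for a suitable $\eta=\eta_0$ depending only on the data, $q$ takes at most $n+1$ values on every ball of radius $\eta_0r/2$.
\end{lemma}
\begin{proof}
We choose the radii in order. When $t_v$ is to be chosen, consider the set $F=B(v,4r)$ and all intersections $F$ of at most $n$ earlier shells which meet this ball. There are at most $m\lesssim1$ such sets. By Fubini's theorem, the average of $\mu(F\cap\Sigma_v)$ over $t_v\in(r,2r)$ is at most $2\eta\mu(F)$. Hence some $t_v$ gives $\mu(F\cap\Sigma_v)\le4m\eta\mu(F)$ for all these $F$. Induction on $j$ yields \eqref{eq:shell}.

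Suppose that $q$ takes the values $v_0<\dots<v_j$ on a set of diameter at most $\eta r$. For $i<j$, this set meets both $\bar B(v_i,t_{v_i})$ and its complement, so it lies in $\Sigma_{v_i}$. If the set is a ball of radius $\eta r/2$ and $j=n+1$, then (AR) and \eqref{eq:shell} give $\eta^n\lesssim\eta^{n+1}$, which fails for $\eta$ close to zero.
\end{proof}

\subsection{Comparison with singular chains}
In this subsection $X$ is controlled and $N$ is an $r$-net, with $r$ small. Let $\cS_*$ be the augmented complex generated by the singular simplices of diameter at most $r$. These simplices compute the homology and cohomology of open sets and of pairs of open sets \cite[Proposition 2.21]{hat02}. Listing the vertices of a singular simplex defines a chain map $V\colon\cS_*\to C_*(X,r)$.

\begin{lemma}\label{lem:gamma}
There are a constant $L\ge3$, depending only on the data, and a chain map $\Gamma\colon C_*(X,cR_0)\to\cS_*$, defined in degrees at most $n+1$, with the following properties.
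\begin{enumerate}
\item The chain $\Gamma\sigma$ lies within distance $L\diam\sigma$ of $\sigma$.
\item In degrees at most $n$, the map $\Gamma\pi V$ is chain homotopic to the identity of $\cS_*$, by a homotopy which moves supports by at most $Lr$.
\item For small $s\ge r$ we have $\mathrm{id}-\pi V\Gamma=bh+hb$ on $C_*(N,s)$ in degrees at most $n$. Here $h\sigma\in C_*(N,Ls)$ lies within distance $Ls$ of $\sigma$, and $h=0$ in degree $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma[v]$ be the point $v$. If $\Gamma$ is defined on the faces of $\sigma$, then $\Gamma b\sigma$ is a reduced cycle in a ball of radius $\lesssim\diam\sigma$, and (LA) provides $\Gamma\sigma$. The homotopy in (2) is constructed by the same induction, in balls of radius $\lesssim r$. Claim (3) follows from (1) and Lemma \ref{lem:carrier} after enlarging $L$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $r\le s\le R$ be small and $0\le k\le n$. Every cycle $P\in C_k(N\cap B(x,R),s;G)$ bounds a chain $Q\in C_{k+1}(N\cap B(x,CR),Ls;G)$ with $\|Q\|_1\le C'\|P\|_1$. Here $C$ depends only on the data, and $C'$ also on $R/r$.
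\end{lemma}
\begin{proof}
By (LA), $\Gamma P$ bounds a chain $Q'\in\cS_{k+1}\otimes G$ in $B(x,\kappa(L+1)R)$. Then $P=b(\pi VQ'+hP)$. Lemma \ref{lem:linear} replaces this filling by one with the required norm.
\end{proof}

\section{Metric currents}\label{sec:currents}

We refer to \cite{ak00} for the theory of metric currents and list the facts that we need. Mass is lower semicontinuous on open sets under weak convergence. A sequence of normal currents supported in a fixed compact set, with bounded masses and boundary masses, has a subsequence converging weakly to a normal current. The limit is integral if all terms are \cite[Theorems 5.2 and 8.5]{ak00}. Integer rectifiability is preserved by restriction to Borel sets and by convergence in mass. Since $X$ has zero Hausdorff $(n+1)$-measure, $\bN_k(X)=0$ for $k>n$ \cite[Theorem 3.9]{ak00}.

Let $T\in\bN_k(X)$, $k\ge1$, and let $f$ be Lipschitz. Then
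\begin{equation}\label{eq:leibniz}
\|\partial(T\lfloor f)\|\le|f|\,\|\partial T\|+\Lip(f)\|T\|.
\end{equation}
By \cite[Theorem 5.6]{ak00}, the slices $\langle T,f,t\rangle=\partial(T\lfloor\{f\le t\})-(\partial T)\lfloor\{f\le t\}$ satisfy
\begin{equation}\label{eq:slice}
\int_0^\eps\bM(\langle T,f,t\rangle)\ud t\le\Lip(f)\,\|T\|(\{0<f<\eps\}).
\end{equation}
If $T$ is a $k$-cycle supported in $B(x,R)$, $k\ge 0$, then replacing $f_0$ by $f_0-f_0(x)$ shows that
\begin{equation}\label{eq:smallcycle}
|T(f_0,\dots,f_k)|\le R\,\bM(T)\Lip(f_0)\cdots\Lip(f_k).
\end{equation}

We treat two complexes $\cC_*$ of currents in parallel. Each comes with a coefficient group $G$, a norm on currents $T$, and a norm on simplicial chains $P$ in an $r$-net:
\[
\begin{array}{llll}
\cC_*=\bI_*(X):&G=\Z,&|T|=\bM(T),&|P|=\|P\|_1;\\[3pt]
\cC_*=\bN^\infty_*(X):&G=\R,&|T|=\big\|\,\mathrm d\|T\|/\mathrm d\mu\,\big\|_{L^\infty},&|P|=r^{-n}\|P\|_\infty.
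\end{array}
\]
We call these the \emph{integral case} and the \emph{bounded case}. Both complexes are augmented by $\cC_{-1}=G$ and $\partial T=T(1)$ for $T\in\cC_0$.

\begin{definition}\label{def:real}
Let $E$ be a subset of an $r$-net and $K\ge1$. A \emph{realization} of $C_*(E,Kr;G)$ is a chain map $\Lambda\colon C_*(E,Kr;G)\to\cC_*$, defined in degrees at most $n+1$, such that, for every $p$-simplex $\sigma$ with $p\ge 0$, the current $\Lambda\sigma$ is supported within distance $Cr$ of $\sigma$ and $|\Lambda\sigma|\le Cr^p|\sigma|$. Here $C$ depends only on the data and on $K$.
\end{definition}

Since the supports of the currents $\Lambda\sigma$ have bounded overlap, a realization satisfies $|\Lambda P|\lesssim r^p|P|$ for all $p$-chains $P$.

\section{Poincar\'e duality and realizations}\label{sec:duality}

In this section we prove the following proposition, on which all our results rest.

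\begin{proposition}\label{prop:real}
Let $X$ be controlled, $K\ge1$, $o\in X$ and $0<\rho<R_0/4$. Let $N$ be an $r$-net with $r\le c\rho$. Then $C_*(N\cap B(o,\rho/4),Kr;G)$ has a realization, both in the integral and in the bounded case.
\end{proposition}

It is essential that the constants of the realization do not depend on $\rho/r$.

By (LA), every loop in $B(o,2\rho)$ is null-homologous in $X$. Hence this ball is orientable, and we fix an orientation. In the rest of the section, balls with other centers have their center in $B(o,\rho/2)$, and all lengths other than $\rho$ are at most $c\rho$. Thus all cochains below are supported in $B(o,3\rho/4)$.

\subsection{Compactly supported cocycles}
The orientation determines a class in $H_n(X,X\setminus\bar B(o,\rho))$. Let $\zeta$ be a singular chain which represents it and has sufficiently small simplices. The \emph{degree} of a cocycle $u\in C^n(X,t)$ is
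\[
\deg u=u(V\zeta).
\]
It does not depend on $\zeta$. It vanishes on coboundaries of cochains supported in $B(o,\rho)$, because $\partial\zeta$ lies outside this ball. The same definition applies to real cocycles.

By Lemma \ref{lem:carrier}, if $u\in C^n(E,7r)$ is a cocycle, then
\begin{equation}\label{eq:deg}
\deg(u\circ\varphi)\ \text{ is the same for all $r$-partitions $\varphi$ with values in $E$.}
\end{equation}
For a cocycle $u\in C^n(N,s)$ with $s\ge7r$, we denote this number by $\deg u$.

\begin{lemma}\label{lem:dual}
Let $7r\le s\le R$.
\begin{enumerate}
\item For every $x$, there is a cocycle in $C^n(N,s)$ of degree one supported in $B(x,Cs)$.
\item Let $0\le j\le n$, and let $u\in C^j(N,Ls)$ be a cocycle supported in $B(x,R)$. If $j=n$, assume that $\deg u=0$. Then the restriction of $u$ to $C_j(N,s)$ is $b^*w$ for some $w\in C^{j-1}(N,s)$ supported in $B(x,CR)$.
\end{enumerate}
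\end{lemma}
\begin{proof}
(1) Let $u'$ be a singular cocycle of the pair $(X,X\setminus\{x\})$ with $u'(\zeta)=1$, and set $u=u'\Gamma$. By Lemma \ref{lem:gamma}(1), $u$ is supported in $B(x,Cs)$. By Lemma \ref{lem:gamma}(2), and since $\partial\zeta$ is far from $x$, we have $\deg u=u'(\Gamma\pi V\zeta)=u'(\zeta)=1$.

(2) The cocycle $u'=u\pi V$ on $\cS_*$ vanishes on the simplices contained in $X\setminus\bar B(x,R+r)$. It thus defines a class in $H^j_c(U)$, where $U=B(x,2R)$. Let $U'=B(x,2\kappa R)$. Poincar\'e duality \cite[Theorem 3.35]{hat02} commutes with inclusions of open sets, so it identifies the map $H^j_c(U)\to H^j_c(U')$ with $H_{n-j}(U)\to H_{n-j}(U')$. For $j=n$, the class dual to $u'$ has augmentation $u'(\zeta)=\deg u=0$. By (LA), the class of $u'$ therefore vanishes in $H^j_c(U')$ in all cases.

This means that $u'=w'\circ\partial$ for a cochain $w'$ which vanishes on the simplices disjoint from some compact subset of $U'$; for $j=0$ we have $w'=0$. Since $u$ is a cocycle on $C_*(N,Ls)$, Lemma \ref{lem:gamma}(3) gives
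\[
u=u\pi V\Gamma+uhb=b^*(w'\Gamma+uh)\quad\text{on }C_j(N,s).
\]
The cochain $w=w'\Gamma+uh$ is supported in $B(x,CR)$.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $s=Kr$ with $K\ge7L$, and let $K'\ge1$. Every cocycle $u\in C^n(N,s)$ supported in $B(x,K'r)$ satisfies $|\deg u|\lesssim\|u\|_\infty$. Moreover, the cocycle in Lemma \ref{lem:dual}(1) can be chosen with $\|u\|_\infty\lesssim1$.
\end{lemma}
\begin{proof}
Let $R=\max\{K'r,Cs\}$, with $C$ as in Lemma \ref{lem:dual}. Let $Z$ be the group of cocycles in $C^n(N,s)$ supported in $B(x,R)$. Let $Z_0\subset Z$ consist of those whose restriction to $C_n(N,s/L)$ is the coboundary of a cochain supported in $B(x,CR)$. By Lemma \ref{lem:dual}, $\deg\colon Z\to\Z$ is surjective and has kernel $Z_0$. Hence $\deg$ is determined, up to sign, by the pair $(Z,Z_0)$.

This pair is in turn determined by the following configuration: the finite set $N\cap B(x,CR+s)$, its subsets lying in $B(x,R)$ and in $B(x,CR)$, and the pairs of its points at distance at most $s$ and at most $s/L$. The set has $\lesssim1$ points, so the configuration belongs, up to isomorphism, to a finite list depending only on the data, $K$ and $K'$. For each configuration, $\deg$ is a bounded linear functional which takes the value one. Taking the maximum over the list proves both claims; for the second we take $K'=1$.
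\end{proof}

\subsection{Fundamental chains}

\begin{lemma}\label{lem:fund}
Let $N_\delta$ be a $\delta$-net, and let $q_\delta\colon X\to N_\delta$ be the ball partition of Lemma \ref{lem:shell} with $\eta=\eta_0$. If the simplices of $\zeta$ are sufficiently small, then $z_\delta=q_\delta V\zeta$ belongs to $C_n(N_\delta,5\delta)$, and its coefficients on the simplices in $B(o,\rho/2)$ have absolute value $\lesssim1$.
\end{lemma}
\begin{proof}
The first claim holds because $q_\delta$ moves points by at most $2\delta$. Let $\tau$ be an $n$-simplex of $C_*(N_\delta,5\delta)$ in $B(o,\rho/2)$, and let $t=\eta_0\delta/4$. Define $u\in C^n(X,t)$ by letting $u(\sigma)$ be the coefficient of $\tau$ in $q_\delta\sigma$. By Lemma \ref{lem:shell}, $q_\delta$ annihilates $C_{n+1}(X,t)$. Hence $u$ is a cocycle. It has values in $\{0,\pm1\}$, it is supported in a ball of radius $8\delta$, and $\deg u$ is the coefficient of $\tau$ in $z_\delta$.

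Let $N'$ be a $t/(7L)$-net. Apply \eqref{eq:deg} with $E=X$ to the identity and to a nearest point map onto $N'$. This shows that $u$ has the same degree as its restriction to $C_n(N',t)$. Lemma \ref{lem:degree}, applied to $N'$, bounds this degree in terms of the data.
\end{proof}

\subsection{Dual cells -- Proof of Proposition \ref{prop:real}}
Let $E=N\cap B(o,\rho/4)$ and $s_k=7L^{n+1-k}r$.

\emph{Step 1: From simplices to cochains.} We construct homomorphisms
\[
D\colon C_k(E,Kr)\to C^{n-k}(N,s_k),\qquad0\le k\le n+1,
\]
such that $D\sigma$ is supported within distance $Cr$ of $\sigma$, $\|D\sigma\|_\infty\lesssim1$, each $D[v]$ is a cocycle of degree one, and
\begin{equation}\label{eq:D}
b^*D\sigma=Db\sigma\quad\text{on }C_{n-k+1}(N,s_k),\qquad k\ge1.
\end{equation}
For $k=0$ we use Lemma \ref{lem:degree}. Suppose that $D$ is defined on the faces of a $k$-simplex $\sigma$. Then $Db\sigma$ is a bounded cocycle supported near $\sigma$, and it has degree zero if $k=1$. By Lemma \ref{lem:dual}(2), equation \eqref{eq:D} has a solution supported in a ball of radius $Cr$. With this condition on the support, \eqref{eq:D} is a linear system of bounded size, so Lemma \ref{lem:linear} provides a bounded solution. For $k=n+1$ the conclusion is that $Db\sigma=0$.

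\emph{Step 2: From cochains to fine chains.} Let $0<\delta<r/12$, and let $z_\delta$ be as in Lemma \ref{lem:fund}. In the bounded case, let $\varphi$ be a Lipschitz partition for $N$. In the integral case, let $\varphi$ be the ball partition for $N$ given by Lemma \ref{lem:shell} with $\eta=12\delta/r$.

For a $j$-cochain $u$ and $x_0<\dots<x_p$ in $N_\delta$, the cap product is
\[
[x_0,\dots,x_p]\frown u=u([x_0,\dots,x_j])\,[x_j,\dots,x_p].
\]
For $j<n$ it satisfies $b(z_\delta\frown u)=(-1)^j(bz_\delta\frown u-z_\delta\frown b^*u)$. For a $k$-simplex $\sigma$ with $k\le n$, we set
\[
\Lambda_\delta\sigma=e_k\,z_\delta\frown(D\sigma\circ\varphi)\in C_k(N_\delta,5\delta;G),
\]
where $e_0=1$ and $e_k=(-1)^{n-k+1}e_{k-1}$. In degree $n+1$ we set $\Lambda_\delta=0$. The chain $bz_\delta$ lies outside $B(o,3\rho/4)$, so \eqref{eq:D} gives $b\Lambda_\delta\sigma=\Lambda_\delta b\sigma$ for $1\le k\le n+1$. The augmentation of $\Lambda_\delta[v]$ is $D[v](\varphi q_\delta V\zeta)$. This equals one by \eqref{eq:deg}, since $\varphi\circ q_\delta$ is an $r$-partition. Thus $\Lambda_\delta$ is a chain map, and $\Lambda_\delta\sigma$ lies within distance $Cr$ of $\sigma$.

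\emph{Step 3: Counting.} Let $j=n-k$. Each point of $N_\delta$ is a vertex of $\lesssim1$ simplices of $z_\delta$, and the relevant coefficients of $z_\delta$ are bounded by Lemma \ref{lem:fund}.

In the bounded case, the chain
\[
\varphi[x_0,\dots,x_j]=\varphi(x_0)\wedge(\varphi(x_1)-\varphi(x_0))\wedge\dots\wedge(\varphi(x_j)-\varphi(x_0))
\]
has $\ell^1$-norm $\lesssim(\delta/r)^j$ whenever $[x_0,\dots,x_j]$ has diameter at most $5\delta$. Hence
\begin{equation}\label{eq:count1}
\|\Lambda_\delta\sigma\|_\infty\lesssim(\delta/r)^{n-k}.
\end{equation}

In the integral case, a simplex $[x_0,\dots,x_n]$ of $z_\delta$ contributes to $\Lambda_\delta\sigma$ only if it lies within distance $Cr$ of $\sigma$ and the points $\varphi(x_0),\dots,\varphi(x_j)$ are distinct. By Lemma \ref{lem:shell}, the ball $B(x_0,6\delta)$ then lies in $j$ of the boundedly many shells near $\sigma$. The union of these balls has measure $\lesssim(\delta/r)^jr^n$, by \eqref{eq:shell} if $j\ge1$ and by (AR) if $j=0$. Since the balls $B(x_0,\delta/2)$, $x_0\in N_\delta$, are disjoint, $\lesssim(r/\delta)^{n-j}$ simplices contribute. Hence
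\begin{equation}\label{eq:count2}
\|\Lambda_\delta\sigma\|_1\lesssim(r/\delta)^k.
\end{equation}
By \eqref{eq:count1}, this estimate holds in the bounded case too.

\emph{Step 4: The limit.} Embed $X$ isometrically in $\ell^\infty$, and regard each simplex of $\Lambda_\delta\sigma$ as the affine integral current spanned by its vertices. This identification commutes with the boundary, and a $k$-simplex of diameter at most $5\delta$ has mass $\lesssim\delta^k$. By \eqref{eq:count2}, $\bM(\Lambda_\delta\sigma)\lesssim r^k$ uniformly in $\delta$. The same estimate for the faces of $\sigma$ bounds the mass of the boundary. All these currents are supported in the closed convex hull of $\bar B(o,\rho)$, which is compact.

There are finitely many simplices $\sigma$. Hence, along a sequence $\delta\to0$, each $\Lambda_\delta\sigma$ converges weakly to a normal current $\Lambda\sigma$, which is integral in the integral case. The map $\Lambda$ is a chain map and $\bM(\Lambda\sigma)\lesssim r^k$. Since $\Lambda_\delta\sigma$ is supported within distance $5\delta$ of $X$, the limit $\Lambda\sigma$ is a current in $X$. It is supported within distance $Cr$ of $\sigma$.

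In the bounded case, let $F\subset X$ be compact, and let $F_t$ be its open $t$-neighborhood in $\ell^\infty$. By \eqref{eq:count1} and (AR),
\[
\|\Lambda_\delta\sigma\|(F_t)\lesssim(\delta/r)^{n-k}\delta^k\,\#(N_\delta\cap F_{t+5\delta})\lesssim r^{k-n}\mu(X\cap F_{t+6\delta}).
\]
Letting $\delta\to0$ and then $t\to0$, we obtain $\|\Lambda\sigma\|\lesssim r^{k-n}\mu$. \qed

\section{Deformation and filling of cycles}\label{sec:filling}

We say that $\cC_*$ satisfies the \emph{cone inequality in dimension $k$} if every cycle $T\in\cC_k$ supported in a ball $B(x,R)$ of small radius bounds a current $S\in\cC_{k+1}$ supported in $B(x,CR)$ with $|S|\lesssim R|T|$. In this section we deduce the cone inequalities from Proposition \ref{prop:real}.

\subsection{The double complex}
This subsection does not use (LA). Let $N$ be an $r$-net, with $r$ small. The groups $C_p(N)\otimes\cC_m$, $p,m\ge-1$, carry the two commuting differentials $b$ and $\partial$. Note that $C_{-1}(N)\otimes\cC_m=\cC_m$ and $C_p(N)\otimes\cC_{-1}=C_p(N;G)$. We only use degrees $p\le n+1$.

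Let $W=\sum_\sigma\sigma\otimes W_\sigma\in C_p(N)\otimes\cC_m$, $m\ge0$, where $\sigma$ runs over the simplices with increasing vertices. We say that $W$ is \emph{$K$-local} if $\spt W_\sigma\subset\bar B(v,Kr)$ for all $\sigma$ and all vertices $v$ of $\sigma$. We set $|W|=\sum_\sigma|W_\sigma|$ in the integral case and $|W|=\max_\sigma|W_\sigma|$ in the bounded case. Finally, let $[W]=|W|+r|\partial W|$ if $m\ge1$, and $[W]=|W|$ if $m=0$. Both differentials preserve $K$-locality, and $|bW|\lesssim|W|$ if $W$ is $K$-local and $p\ge1$.

\begin{lemma}\label{lem:row}
Let $K\ge2$, $p\ge-1$ and $m\ge0$. If $W\in C_p(N)\otimes\cC_m$ is $K$-local and $bW=0$, then $W=bW'$ for a $K$-local $W'$ with $[W']\lesssim[W]$. The coefficients of $W'$ are supported in $\bigcup_\sigma\spt W_\sigma$.
\end{lemma}
For $p=-1$ the hypotheses on $W$ are void.
\begin{proof}
Given a Lipschitz partition or a ball partition $\varphi$, let
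\[
W'=\sum_{v,\sigma}(v\wedge\sigma)\otimes(W_\sigma\lfloor\varphi_v).
\]
By \eqref{eq:cone} and $bW=0$, we have $bW'=W$. The claims on locality and supports are clear, and $|W'|\lesssim|W|$. It remains to estimate $\partial W'$ when $m\ge1$. In the bounded case, we take a Lipschitz partition and apply \eqref{eq:leibniz}.

In the integral case, let $\nu=\sum_\sigma\|W_\sigma\|$. Choose $t_v\in(r,2r)$ at which the monotone function $t\mapsto\nu(\bar B(v,t))$ has a derivative not exceeding $\nu(\bar B(v,2r))/r$. Let $\varphi$ be the corresponding ball partition. Let $g_v$ be the maximum of $d(\cdot,v)-t_v$ and the functions $t_w-d(\cdot,w)$ for $w<v$ with $d(w,v)\le4r$. Then $g_v$ is $1$-Lipschitz. The spheres $\{d(\cdot,w)=t_w\}$ are $\nu$-null, so $\varphi_v$ agrees $\nu$-almost everywhere with the characteristic function of $\{g_v\le0\}$. A point with $0<g_v<\eps$ satisfies $|d(\cdot,w)-t_w|<\eps$ for some $w\in N\cap\bar B(v,4r)$. Hence
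\[
\limsup_{\eps\to0}\eps^{-1}\nu(\{0<g_v<\eps\})\lesssim\nu(\bar B(v,6r))/r.
\]
Apply \eqref{eq:slice} to the currents $W_\sigma$ and sum over $\sigma$. Passing to the limit along suitable levels $t\downarrow0$, we obtain by lower semicontinuity of mass that
\[
\sum_\sigma\bM(\partial(W_\sigma\lfloor\varphi_v))\lesssim\frac{\nu(\bar B(v,6r))}r+\sum_\sigma\|\partial W_\sigma\|(\bar B(v,2r)).
\]
Thus the currents $W_\sigma\lfloor\varphi_v$ are integral. Summation over $v$ gives $[W']\lesssim[W]$.
\end{proof}

Let $\Lambda$ be a realization of $C_*(E,Kr;G)$, and let $P=\sum P_\sigma\sigma\in C_k(E,Kr;G)$ be a cycle, $0\le k\le n$. With $\epsilon_p=(-1)^{p(p+1)/2}$, we set
\[
W^p=\epsilon_p\sum_{\sigma=[v_0<\dots<v_k]}P_\sigma\,[v_0,\dots,v_p]\otimes\Lambda[v_p,\dots,v_k],\qquad0\le p\le k.
\]
These elements are $C$-local and $|W^p|\lesssim r^{k-p}|P|$. Since the Alexander--Whitney diagonal and $\Lambda$ are chain maps, and $bP=0$, we have
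\begin{equation}\label{eq:AW}
bW^0=\Lambda P,\qquad bW^p=\partial W^{p-1}\quad(1\le p\le k),\qquad\partial W^k=\epsilon_kP.
\end{equation}

\begin{lemma}\label{lem:inj}
If $\Lambda P=\partial S$ for some $S\in\cC_{k+1}$, then $P$ bounds a chain in $C_{k+1}(N,Cr;G)$ whose vertices lie within distance $Cr$ of the union of $\spt S$ and the vertices of $P$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:row} gives successively $C$-local elements $S^p\in C_p(N)\otimes\cC_{k+1-p}$ with $bS^0=S$ and $bS^{p+1}=W^p-\partial S^p$ for $0\le p\le k$. Indeed, by \eqref{eq:AW}, $b$ annihilates each right-hand side. Applying $\partial$ to the last equation, we get $b(\partial S^{k+1})=\epsilon_kP$.
\end{proof}

\begin{lemma}\label{lem:deform}
Let $T\in\cC_k$ be a cycle, $0\le k\le n$, and assume the cone inequalities in the dimensions $0,\dots,k-1$. Let $\Lambda$ be a realization of $C_*(E,Kr;G)$, where $K\ge4$ and $E$ contains the set $E_T$ of points of $N$ within distance $2r$ of $\spt T$. Then
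\[
T=\Lambda P+\sum_{v\in E_T}Z_v,
\]
where $P\in C_k(E_T,4r;G)$ is a cycle, each $Z_v\in\cC_k$ is a cycle supported in $B(v,Cr)$, and
\[
|P|\lesssim r^{-k}|T|,\qquad\Big|\sum_v[v]\otimes Z_v\Big|\lesssim|T|.
\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:row} gives successively $2$-local elements $T^p\in C_p(N)\otimes\cC_{k-p}$, with coefficients supported in $\spt T$, such that
\[
bT^0=T,\qquad bT^p=\partial T^{p-1}\quad(1\le p\le k),\qquad[T^p]\lesssim r^{-p}|T|.
\]
Then $P=\epsilon_k\partial T^k$ is a cycle in $C_k(E_T,4r;G)$ and $|P|\lesssim|T^k|\lesssim r^{-k}|T|$. Let $W^p$ be as above and $Y^p=T^p-W^p$. By \eqref{eq:AW},
\[
bY^0=T-\Lambda P,\qquad bY^p=\partial Y^{p-1},\qquad\partial Y^k=0,\qquad|Y^p|\lesssim r^{-p}|T|.
\]

We now define $C$-local elements $U^k,\dots,U^0$ with $\partial U^p=0$, $bU^p=bY^p$ and $|U^p|\lesssim r^{-p}|T|$. Let $U^k=Y^k$. Suppose that $U^p$ is defined and $p\ge1$. Its coefficients are cycles of dimension $k-p<k$ in balls of radius $Cr$. Filling them by the cone inequality, we obtain a $C$-local $F^p$ with $\partial F^p=U^p$ and $|F^p|\lesssim r^{1-p}|T|$. Set $U^{p-1}=Y^{p-1}-bF^p$. Then $\partial U^{p-1}=bY^p-bU^p=0$, and the other two properties are clear.

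All simplices which occur have their vertices in $E_T$. Writing $U^0=\sum_v[v]\otimes Z_v$, we have $\sum_vZ_v=bU^0=T-\Lambda P$.
\end{proof}

\subsection{The cone inequality}

\begin{proposition}\label{prop:cone}
If $X$ is controlled, then $\bI_*(X)$ and $\bN^\infty_*(X)$ satisfy the cone inequality in all dimensions $k\ge0$.
\end{proposition}
\begin{proof}
We argue by induction on $k=0,\dots,n$. Let $T\in\cC_k$ be a cycle supported in $B(x,R)$, with $R$ small. Let $N$ be an $r$-net, where $r=\eps R$ and $\eps>0$ will be chosen close to zero, in terms of the data. The constants $C_0,C_1,C_2$ below do not depend on $\eps$.

Choose $C_0\ge2$ so that Lemma \ref{lem:fill} fills the cycles of $C_k(N\cap B(x,2R),4r;G)$ in the complex $C_*(N\cap B(x,C_0R),4Lr;G)$. By Proposition \ref{prop:real}, with $\rho=4C_0R$, this complex has a realization $\Lambda$. Let $T=\Lambda P+\sum Z_v$ as in Lemma \ref{lem:deform}, and let $P=bQ$ as in Lemma \ref{lem:fill}. With $S_T=\Lambda Q$ we obtain
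\begin{equation}\label{eq:step}
T=\partial S_T+\sum_vZ_v,\qquad|S_T|\le C(\eps)R|T|,\qquad\spt S_T\subset B(x,2C_0R).
\end{equation}
Here $v$ ranges over $N\cap B(x,2R)$, and $Z_v$ is a cycle in $B(v,\theta R)$, where $\theta=C_1\eps$. The balls $B(v,2C_0\theta R)$ lie in $B(x,2C_0R)$. Their radius is a fixed multiple of $r$, so their overlap is bounded independently of $\eps$. Hence, in the integral and in the bounded case respectively,
\begin{equation}\label{eq:growth}
\sum_v|Z_v|\le C_2|T|,\qquad\sum_v|Z_v|\,\chi_{B(v,2C_0\theta R)}\le C_2|T|\,\chi_{B(x,2C_0R)}.
\end{equation}
We may assume that $C_2\ge1$, and we fix $\eps$ so that $C_2\theta\le1/2$.

Apply \eqref{eq:step} to each $Z_v$, and iterate. After $j$ steps,
\[
T=\partial(S_0+\dots+S_{j-1})+\sum_iT_{j,i},
\]
where the $T_{j,i}$ are finitely many cycles in balls of radius $\theta^jR$, and $S_l=\sum_iS_{T_{l,i}}$. By induction, the cycles $T_{j,i}$ satisfy \eqref{eq:growth} with $C_2^j$ and $\theta^j$ in place of $C_2$ and $\theta$. Therefore $S_j$ is supported in $B(x,2C_0R)$ and
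\[
|S_j|\le C(\eps)\,\theta^jR\,C_2^j|T|\le2^{-j}C(\eps)R|T|.
\]
Thus $S=\sum_jS_j$ converges in mass and $|S|\lesssim R|T|$. In both cases, \eqref{eq:growth} also gives $\sum_i\bM(T_{j,i})=O(C_2^j)$. By \eqref{eq:smallcycle}, $\sum_iT_{j,i}\to0$ weakly as $j\to\infty$. Hence $\partial S=T$, and consequently $S\in\cC_{k+1}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:iso} and \ref{thm:cone}}\label{sec:global}
Whenever the cone inequalities hold, the whole complex $C_*(N,Kr;G)$ has a realization for small $r$. Indeed, let $\Lambda[v]$ be the point mass at $v$ in the integral case, and the normalized restriction of $\mu$ to $B(v,r)$ in the bounded case. By induction on the dimension, let $\Lambda\sigma$ be a filling of the cycle $\Lambda b\sigma$ given by the cone inequality. Filling also the cycles $Z_v$ of Lemma \ref{lem:deform}, we obtain a deformation theorem.

\begin{theorem}\label{thm:deform}
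Let $X$ be controlled, let $N$ be an $r$-net with $r$ small, and let $\Lambda$ be a realization of $C_*(N,4Lr;G)$. Every cycle $T\in\cC_k$ can be written as $T=\Lambda P+\partial S$, where $P\in C_k(N,4r;G)$ is a cycle, $S\in\cC_{k+1}$ is supported within distance $Cr$ of $\spt T$, and
\[
|P|\le Cr^{-k}|T|,\qquad|S|\le Cr|T|.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
We may assume that $T\ne0$. Apply Theorem \ref{thm:deform} with $r=(2C\,\bM(T))^{1/k}$. The integer chain $P$ has $\|P\|_1\le1/2$, so $P=0$ and $T=\partial S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
By Proposition \ref{prop:cone}, (1) implies (2). Assume (2), and let constants depend on those in (2). Let $z$ be a reduced singular $k$-cycle in $B(x,R)$, where $R$ is small compared with $R_0$ and $R_1$. Since $X$ is an $n$-manifold, we may assume that $k\le n$. Take $r$ much smaller than $R$, an $r$-net $N$, and an integral realization $\Lambda$ of $C_*(N,3r)$ constructed as above. Subdivide $z$ into simplices of diameter at most $r$, and let $P=\pi Vz$.

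The cycle $\Lambda P$ is supported in $B(x,2R)$, so it bounds in $B(x,2CR)$. By Lemma \ref{lem:inj}, $P=bQ$ with $Q\in C_{k+1}(N\cap B(x,3CR),C'r)$, where $C'$ does not depend on $r$. The manifold $X$ is uniformly locally contractible on the compact ball $\bar B(x,5CR)$. Hence, if $r$ is small enough, the inductions in Lemma \ref{lem:gamma}(1) and (2) can be carried out for the simplices involved, with all chains staying within distance $R$ of the given simplex. Then $z$ is homologous in $B(x,4CR)$ to $\Gamma P=\partial\Gamma Q$. This proves (1) with $\kappa=4C$.
\end{proof}

\section{The homotopy formula}\label{sec:homotopy}

In this section we prove Theorem \ref{thm:hom}. We approximate a current by simplicial chains at all dyadic scales, and then realize the homotopies between consecutive approximations.

\begin{proof}[Proof of Theorem \ref{thm:hom}]
For $j\ge0$, let $N_j$ be an $r_j$-net, $r_j=2^{-j}r$, with a Lipschitz partition $\varphi^j$. If a ball $B=B(o,r)$ is given, we take $o\in N_0$ and replace $\varphi^0$ by $\chi[o]+(1-\chi)\varphi^0$. Here $\chi\colon X\to[0,1]$ is $1/r$-Lipschitz, equal to one on $B$, and supported in $\bar B(o,2r)$.

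\emph{Step 1: A realization at all scales.} Consider the simplicial complex on the disjoint union of the nets $N_j$ whose simplices of \emph{level} $j$ are the subsets of $N_j\sqcup N_{j+1}$ of diameter at most $8r_j$. A simplex has at most two levels, and these are consecutive. For $v\in N_j$, let $\Lambda[v]$ be the normalized restriction of $\mu$ to $B(v,r_j)$. As in Section \ref{sec:global}, the bounded case of Proposition \ref{prop:cone} extends $\Lambda$ to a chain map into $\bN_*^\infty(X)$ in degrees at most $n+1$. For a $p$-simplex $\sigma$ of level $j$ with a vertex $v$, it satisfies
\begin{equation}\label{eq:tele}
\|\Lambda\sigma\|\lesssim r_j^{p-n}\,\mu\lfloor B(v,Cr_j).
\end{equation}

\emph{Step 2: Simplicial approximation.} For a normal $k$-current $T$ and a locally finite Lipschitz partition of unity $\psi=(\psi_v)$, let
\[
P_\psi T=\sum_{v_0,\dots,v_k}T(\psi_{v_0},\dots,\psi_{v_k})\,[v_0,\dots,v_k].
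\]
This is a finite sum, and $bP_\psi=P_\psi\partial$. Indeed, $\sum_v\psi_v=1$, so the faces omitting $v_i$ sum to zero for each $i\ge1$, and the faces omitting $v_0$ sum to $P_\psi\partial T$. We write $P_j=P_{\varphi^j}$. By locality, $P_jT\in C_k(N_j,8r_j;\R)$.

By \cite[Theorem 2.9]{wen05}, the formula
\[
([0,1]\times T)(f_0,\dots,f_{k+1})=\sum_{i=1}^{k+1}(-1)^{i+1}\int_0^1T(f_0^t\,\partial_tf_i^t,f_1^t,\dots,\widehat{f_i^t},\dots,f_{k+1}^t)\ud t,
\]
where $f^t=f(t,\cdot)$, defines a normal current on $[0,1]\times X$ with boundary $\{1\}\times T-\{0\}\times T-[0,1]\times\partial T$. Here and below, terms containing $\partial T$ are omitted for $k=0$. Let $\psi=(1-t)\varphi^j+t\varphi^{j+1}$, which is a partition of unity on $[0,1]\times X$ indexed by $N_j\sqcup N_{j+1}$. Then $Q_jT=P_\psi([0,1]\times T)$ is a chain of level $j$, and
\begin{equation}\label{eq:prism}
P_{j+1}T-P_jT=bQ_jT+Q_j\partial T.
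\end{equation}
The coefficients of $P_jT$ and $Q_jT$ on a simplex with a vertex $v$ have absolute value $\lesssim r_j^{-k}\|T\|(B(v,Cr_j))$. By \eqref{eq:tele},
\begin{equation}\label{eq:dens}
\frac{\mathrm d\|\Lambda P_jT\|}{\mathrm d\mu}(x)+\frac1{r_j}\frac{\mathrm d\|\Lambda Q_jT\|}{\mathrm d\mu}(x)\lesssim\frac{\|T\|(B(x,Cr_j))}{r_j^n}.
\end{equation}
In particular, $\bM(\Lambda P_jT)\lesssim\bM(T)$ and $\bM(\Lambda Q_jT)\lesssim r_j\bM(T)$ by Fubini's theorem. We define
\[
\sR T=\Lambda P_0T,\qquad\sH T=\sum_{j=0}^\infty\Lambda Q_jT.
\]
The series converges in mass. Since $n\ge2$, the sum of $r_j^{1-n}$ over those $j$ with $Cr_j>d(x,y)$ is $\lesssim d(x,y)^{1-n}$. Thus \eqref{eq:dens} implies \eqref{eq:kernel}. The claim on currents supported in $B$ follows from the choice of $\varphi^0$.

\emph{Step 3: Identification of the limit.} By \eqref{eq:prism}, the currents $\Lambda P_jT$ converge weakly to
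\[
\sJ T=\sR T+\partial\sH T+\sH\partial T.
\]
They have bounded masses and boundary masses, so $\sJ T$ is normal, and $\partial\sJ=\sJ\partial$. By \eqref{eq:dens}, the $\|\Lambda P_jT\|$-measure of an open set is at most a constant times the $\|T\|$-measure of its $Cr_j$-neighborhood. Lower semicontinuity gives $\|\sJ T\|\lesssim\|T\|$.

Let $f$ be Lipschitz. For every $a\in\mathbb Q$, the current
\[
Y=\sJ(T\lfloor f)-(\sJ T)\lfloor f=\sJ(T\lfloor(f-a))-(\sJ T)\lfloor(f-a)
\]
satisfies $\|Y\|\lesssim|f-a|\,\|T\|$. Taking the infimum of the densities over $a$, we get $Y=0$.

We show by induction on $k$ that $\sJ T=T$. For $k=0$ this follows from the estimate $|\Lambda P_jT(f)-T(f)|\lesssim r_j\Lip(f)\bM(T)$. For $k\ge1$, the current $\partial(T\lfloor f_0)$ is normal of dimension $k-1$, and hence
\begin{align*}
\sJ T(f_0,\dots,f_k)&=\partial((\sJ T)\lfloor f_0)(f_1,\dots,f_k)=\sJ\partial(T\lfloor f_0)(f_1,\dots,f_k)\\
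&=\partial(T\lfloor f_0)(f_1,\dots,f_k)=T(f_0,\dots,f_k).
\end{align*}
This proves \eqref{eq:hom}, which in turn shows that $\sH T$ is normal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poincare}]
Since $\sR T=0$, we have $\omega(T)-\eta(\partial T)=\omega(\partial\sH T)$. The absolute value of this number is at most $\int g\ud\|\sH T\|$. Now apply \eqref{eq:kernel} and Fubini's theorem.
\end{proof}

If $\|T\|$ is absolutely continuous, let $\|T\|_{L^p}$ be the $L^p$-norm of its density. By (AR), $\cI_{Cr}\mu\lesssim r$. Schur's test and \eqref{eq:kernel} therefore give
\begin{equation}\label{eq:schur}
\|\sH T\|_{L^p}\lesssim r\|T\|_{L^p},\qquad1\le p\le\infty.
\end{equation}

\section{Homology and spectrum}\label{sec:appl}

\subsection{The de Rham theorem -- Proof of Theorem \ref{thm:derham}}
Fix a small $r$. The operator $\sR$ maps $\bN_*(X)$ into $\bN^\infty_*(X)$. By \eqref{eq:schur} and \eqref{eq:hom}, $\sH$ preserves each $\bN^p_*(X)$. Hence the inclusions $\bN^\infty_*(X)\subset\bN^p_*(X)\subset\bN_*(X)$ are chain homotopy equivalences. It remains to compute the homology of the two complexes $\cC_*$. In degrees above $n$ all groups vanish.

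Let $N$ and $\Lambda$ be as in Theorem \ref{thm:deform}. We show that the chain map
\[
\Phi=\Lambda\pi V\colon\cS_*\otimes G\to\cC_*
\]
induces an isomorphism in reduced homology in each degree $k\le n$. Since $\Phi$ preserves augmentations, this suffices.

A cycle $T\in\cC_k$ is homologous to $\Lambda P$ for a cycle $P\in C_k(N,4r;G)$. By Lemma \ref{lem:gamma}(3), $\Lambda P-\Phi\Gamma P=\partial\Lambda hP$. This proves surjectivity. If $z\in\cS_k\otimes G$ is a cycle and $\Phi z$ is a boundary, then Lemma \ref{lem:inj} gives $\pi Vz=bQ$ with $Q\in C_{k+1}(N,Cr;G)$. By Lemma \ref{lem:gamma}(2), $z$ is homologous to $\Gamma\pi Vz=\partial\Gamma Q$. This proves injectivity.

Finally, let $X$ be compact, and let $(T_i)$ be a mass minimizing sequence of integral cycles in a homology class. Write $T_i=\Lambda P_i+\partial S_i$ as in Theorem \ref{thm:deform}. The $P_i$ are bounded integer chains in a finite complex, and the $S_i$ have bounded masses and boundary masses. Along a subsequence, $P_i=P$ is constant and $S_i$ converges weakly to an integral current $S$. The limit $\Lambda P+\partial S$ of the $T_i$ lies in the given class, and it has least mass by lower semicontinuity. \qed

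\subsection{Eigenvalues -- Proof of Theorem \ref{thm:spec}}
Since $M$ has finite volume, (AR) gives $R_0<\infty$ and $\vol M\ge A^{-1}R_0^n$. A smooth $p$-form $\alpha$ defines the normal $p$-current
\[
T_\alpha(f_0,\dots,f_p)=\int_Mf_0\,\langle\alpha,df_1\wedge\dots\wedge df_p\rangle\ud\mu.
\]
We have $\|T_\alpha\|\lesssim|\alpha|\mu$, and $\partial T_\alpha=T_{d^*\alpha}$ for $p\ge1$. Every normal metric current $S$ acts on smooth forms $\omega$ as a classical current, with $|S(\omega)|\lesssim\int|\omega|\ud\|S\|$. These facts follow from \cite[Theorem 11.1]{ak00}, applied in $2$-bilipschitz charts.

Let $p<n$, and let $\nu_{p,1}\le\nu_{p,2}\le\cdots$ be the eigenvalues on coexact $p$-forms. Let $\alpha\ne0$ lie in the span of the first $j$ eigenforms, so that $T_\alpha$ is a boundary. If $T_\alpha=\partial S$ with $\|S\|_{L^2}\lesssim r\|\alpha\|_{L^2}$, then
\[
\|\alpha\|_{L^2}^2=T_\alpha(\alpha)=S(d\alpha)\lesssim r\|\alpha\|_{L^2}\|d\alpha\|_{L^2}\le r\,\nu_{p,j}^{1/2}\|\alpha\|_{L^2}^2,
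\]
and thus $\nu_{p,j}\gtrsim r^{-2}$. We use this observation twice. From here on, constants may also depend on $\Theta$.

First, the operator $\sR=\Lambda P_0$ at scale $r$ factors through $C_p(N_0,8r;\R)$, so its rank is at most $C\vol M/r^n$. Take $r=(2C\vol M/j)^{1/n}$. This length is small if $j\ge j_0$, where $j_0\lesssim1$. The rank is then less than $j$, so we can choose $\alpha$ with $\sR T_\alpha=0$. Then $T_\alpha=\partial\sH T_\alpha$, and \eqref{eq:schur} gives
\begin{equation}\label{eq:weyl}
\nu_{p,j}\gtrsim(j/\vol M)^{2/n}.
\end{equation}

Second, let $j=1$, and let $r$ be a fixed small multiple of $R_0$. Then $N_0$ has $\lesssim1$ points. Since $P_0$ is a chain map, $P_0T_\alpha$ is a boundary in $C_*(N_0,8r;\R)$. By Lemma \ref{lem:linear}, $P_0T_\alpha=bQ$ with
\[
\|Q\|_1\lesssim\|P_0T_\alpha\|_1\lesssim r^{-p}\bM(T_\alpha)\lesssim r^{n/2-p}\|\alpha\|_{L^2}.
\]
The current $S=\Lambda Q+\sH T_\alpha$ has boundary $T_\alpha$. By \eqref{eq:tele} and \eqref{eq:schur}, $\|S\|_{L^2}\lesssim r\|\alpha\|_{L^2}$. Hence $\nu_{p,1}\gtrsim R_0^{-2}$, which gives \eqref{eq:weyl} also for $j<j_0$.

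By the Hodge decomposition, the positive spectrum on $p$-forms is the union of the coexact spectra in degrees $p$ and $p-1$. Thus $\lambda_{p,j}\ge\nu_{p',\lceil j/2\rceil}$ for $p'=p$ or $p'=p-1$, and the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:lott}]
Grove and Petersen \cite{gp88} proved that there are $\kappa\ge1$ and $0<R_0\le1$, depending only on $n$, $D$ and $v$, such that every ball $B(x,r)\subset M$ with $r<R_0$ is contractible in $B(x,\kappa r)$. The Bishop--Gromov inequality gives (AR) and an upper bound for $\vol M$, with constants depending on the same parameters. Now apply Theorem \ref{thm:spec}.
\end{proof}

\section{Final remarks}\label{sec:final}

We close with two known examples which show the limits of Theorem \ref{thm:iso}. They are not used in the proofs.

\subsection{The regularity exponent}
The exponent in (AR) has to be the dimension of the manifold. The first Heisenberg group, with its Carnot--Carath\'eodory metric, is a linearly contractible and Ahlfors $4$-regular metric $3$-manifold. It contains nonzero integral $1$-cycles of arbitrarily small mass. By a theorem of Williams \cite{wil12}, it carries no nonzero $2$-current of finite mass, so none of these cycles has a filling.

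\subsection{Fillings by discs}
Currents cannot be replaced by discs. Consider Semmes's metric on the decomposition space of the Bing double \cite{sem96b}, with the $2^j$ solid tori of generation $j$ scaled by $a^j$. For $2a^3<1$ this is an Ahlfors $3$-regular and linearly locally contractible metric $3$-manifold; see Pankka--Wu \cite{pw14}. By a lemma of Freedman and Skora \cite{fs87}, a disc spanning a meridian of the first torus crosses the tori of generation $j$ essentially at least $2^j$ times. Its area is therefore at least a constant times $(2a^2)^j$. If $2^{-1/2}<a<2^{-1/3}$, then, by self-similarity, there are arbitrarily short loops which bound no Lipschitz disc. By Theorem \ref{thm:iso}, they nevertheless bound integral currents of quadratic mass.

\end{document}
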